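\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\cB}{\overline{\mathbb{B}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\WW}{\mathcal{W}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Sing}{Sing}

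\title{Formal and holomorphic arcs on singular spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A complex space has a space of formal arcs and a space of holomorphic arcs. The comparison problem asks whether they have the same homotopy type once the arcs contained in the singular locus are removed. We prove that they do, for every reduced complex space, by establishing a version of Artin approximation for arcs that is continuous in the arc. We then determine this homotopy type in two cases. For a local complete intersection with rational singularities it is that of the variety itself, and for the cone over a projective manifold without rational curves it is that of the manifold.
\end{abstract}

\maketitle

\section{Introduction}

A formal arc on a complex space $X$ is a solution of the local equations of $X$ in formal power series of one variable. A holomorphic arc is a holomorphic map from the closed unit disc to $X$. Nash \cite{Nas95} introduced arc spaces as a tool to study singularities, and Koll\'ar and N\'emethi \cite{KN15} began the systematic study of the topology of spaces of holomorphic arcs.

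Each kind of arc has its advantages. Formal arcs are accessible through the jet schemes, and hence through birational geometry \cite{Mus01, ELM04}. Holomorphic arcs can be studied with topology and complex analysis, as in the work on the Nash problem in \cite{FdB12}. In this paper we show that the two spaces have the same homotopy type, and we use each of them to compute it for a class of singularities.

Throughout, $X$ is a reduced paracompact complex space, $Z\subset X$ is a closed analytic subset containing $\Sing X$, and $\Sigma\subset X$ is any closed analytic subset. We write
\[
\A=\A(X,Z,\Sigma)\qquad\text{and}\qquad \hA=\hA(X,Z,\Sigma)
\]
for the spaces of holomorphic and of formal arcs $\gamma$ that satisfy $\gamma(0)\in\Sigma$ and are not contained in $Z$. The first has the topology of uniform convergence, and the second that of coefficientwise convergence. The main cases are $Z=\Sing X$ with $\Sigma$ equal to $X$, to $\Sing X$ or to a point. It is the removal of the arcs in $Z$ that makes the topology interesting: otherwise the reparametrization $\gamma(\rho t)$, $\rho\to0$, would retract both spaces onto $\Sigma$.

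\subsection{The comparison problem}

Taylor expansion is a continuous injection $\iota:\A\to\hA$. The \emph{comparison problem}, which goes back to \cite{KN15}, is the following:
\begin{equation}\tag{CP}\label{eq:CP}
\text{is $\iota:\A\to\hA$ a homotopy equivalence?}
\end{equation}
No condition is imposed here on the boundary circle of a holomorphic arc. If the circle is required to avoid $\Sing X$, the resulting space often has infinitely many components and is very different from the space of formal arcs \cite{KN15}.

Individual arcs are compared by the approximation theorems of Greenberg, Artin and Wavrik \cite{Gre66, Art68, Wav75}, and formal one-parameter deformations are compared with convergent ones in \cite{FdB12}. Grinberg and Kazhdan \cite{GK00} and Drinfeld \cite{Dri02} gave finite-dimensional models for the formal neighborhood of an arc, and Budur \cite{Bud26} has recently used such models to construct a cohomology algebra from formal loops. Hauser and Woblistin \cite{HW21} described spaces of formal and of convergent solutions stratum by stratum.

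The difficulty in \eqref{eq:CP} lies between the strata. To correct a truncated arc one divides by a minor of the Jacobian matrix. In a family where the order of this minor jumps, the minor has zeros arbitrarily close to $t=0$, and the division creates poles there. A formal arc has no values at these points, so it does not tell us how to cancel the poles. Our main result is that the answer to \eqref{eq:CP} is nevertheless always affirmative (see Theorem~\ref{thm:comparison}).

\begin{mainthm}\label{main:A}
The map $\iota:\A(X,Z,\Sigma)\to\hA(X,Z,\Sigma)$ is a homotopy equivalence, and both spaces have the homotopy type of a CW complex.
\end{mainthm}

To prove it we filter the arcs by the order of a Jacobian minor. If this order is at most $e$, the nonlinear part of the equations is confined to a finite-dimensional analytic set that depends on $e$ but not on the level of truncation. This set is a variant of Drinfeld's model, and the remaining equations are solved by Tougeron's implicit function argument \cite{Tou72}. The \L ojasiewicz inequality on the model then produces a retraction from approximate solutions to exact ones, which loses only a fixed power of the error. On a disc of radius $\rho$ the error of a truncation is an arbitrarily high power of $\rho$, so the loss is harmless.

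\subsection{The homotopy type of the arc space}

Musta\c t\u a \cite{Mus01} proved that the jet schemes of a local complete intersection with rational singularities are irreducible. The proof of Theorem~\ref{main:A} shows that each step of our filtration is a homotopy retract of an open subset of a jet scheme. This leads to a homotopical counterpart of his theorem. Holomorphic arcs, in turn, give access to singularities that are not rational.

\begin{mainthm}\label{main:B}
The homotopy type of $\A$ and $\hA$ is the following.
\begin{enumerate}[label=(\roman*)]
\item Let $X$ be an algebraic variety which is a local complete intersection with rational singularities, and let $Z\neq X$ and $\Sigma$ be algebraic. Then $\gamma\mapsto\gamma(0)$ is a homotopy equivalence from either space to $\Sigma$.
\item Let $X$ be the affine cone over a projective manifold $S$ that contains no rational curve, let $Z=\{0\}$, and let $\Sigma$ be $X$ or $\{0\}$. Then both spaces are homotopy equivalent to $S$.
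\end{enumerate}
\end{mainthm}

\begin{proof}
Combine Theorem~\ref{main:A} with Theorems~\ref{thm:rational} and~\ref{thm:cones}.
\end{proof}

Part (i) fails for log canonical hypersurfaces, see Example~\ref{ex:examples}. We do not know whether it holds for all log terminal singularities.

\section{Approximation in families}\label{sec:approx}

The goal of this section is to correct approximate arcs to exact ones, continuously and with an estimate.

\subsection{Preliminaries}

We denote by $\DD_r\subset\CC$ and $\BB_r\subset\CC^N$ the open disc and the open ball of radius $r$ around the origin. A holomorphic arc is a map $\cD_1\to X$ that extends holomorphically to a neighborhood of $\cD_1$. We let $\HH_r$ be the Banach space of continuous maps $\cD_r\to\CC^N$ that are holomorphic on $\DD_r$, with the supremum norm.

Suppose that $X$ is closed in an open set $\Omega\subset\CC^N$, and that the components of a holomorphic map $F$ generate its ideal sheaf. A formal arc is then an element $\gamma\in\CC[[t]]^N$ with $\gamma(0)\in\Omega$ and $F\circ\gamma=0$. An $m$-jet is a polynomial $\gamma$ of degree at most $m$ with $\gamma(0)\in\Omega$ and $\ord_t(F\circ\gamma)>m$. For general $X$ these descriptions glue. The $m$-jets form a complex space $\LL_m(X)$, and the formal arcs form the metrizable space $\varprojlim\LL_m(X)$. We write $\pi_m$ for truncation, $\ev(\gamma)=\gamma(0)$ for the center, and $\LL_m(X,\Sigma)$ for the space of $m$-jets centered on $\Sigma$. For $\rho>0$ we put $\gamma^\rho(t)\coloneqq\gamma(\rho t)$.

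\begin{definition}\label{def:chart}
A \emph{chart} is a closed embedding of an open subset of $X$ in an open set $\Omega\subset\CC^N$ containing $\cB_4$, together with the following holomorphic data on $\Omega$:
\begin{enumerate}[label=(\roman*)]
\item a map $F$ whose components generate the ideal sheaf of $X$, and a map $G$ with zero set $\Sigma$;
\item a subfamily $f=(f_1,\dots,f_c)$ of the components of $F$, and a function $g$ that vanishes on $Z$, such that $\{f=0\}\setminus\{g=0\}\subset X$.
\end{enumerate}
We put $\delta\coloneqq\det(\partial f_i/\partial x_j)_{1\le i,j\le c}$ and $h\coloneqq\delta g$, and we require that $|h|\le1$ on $\cB_4$.
\end{definition}

\begin{lemma}\label{lem:charts}
For every formal arc $\gamma$ not contained in $Z$ there is a chart with $\gamma(0)=0$ and $h\circ\gamma\ne0$. If $X$, $Z$ and $\Sigma$ are algebraic, we may take an affine open subset of $X$ in $\Omega=\CC^N$, and polynomial data.
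\end{lemma}

\begin{proof}
Embed a neighborhood of $\gamma(0)$ and choose $F$ and $G$. Consider all the products $\delta g_1g_2$ of the following form: $\delta$ is a maximal minor of the Jacobian matrix of a subfamily $f$ of $F$ with at most $N$ members, $g_1$ is one of finitely many generators of the ideal quotient $((f):\mathcal I_X)$, and $g_2$ is one of finitely many generators of $\mathcal I_Z$.

At a point of $X\setminus Z$, some subfamily $f$ generates $\mathcal I_X$ and has independent differentials, so one of the products is nonzero there. Hence the products cut out $Z$ in $X$. By the Nullstellensatz, one of them does not vanish on $\gamma$. Take $g=g_1g_2$ for this product, reorder and rescale the coordinates, and multiply $g$ by a small constant. The same argument works with polynomials.
\end{proof}

For the rest of this section we fix a chart and an integer $e\ge1$. Put $w\coloneqq1/(3e+3)$ and $r_j\coloneqq2-3wj$, so that $2=r_0>\dots>r_{e+1}=1$. We will use the annuli
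\[
T_j\coloneqq\{r_j-w\le|t|\le r_j\},\qquad 0\le j\le e.
\]
Their open $w$-neighborhoods are pairwise disjoint.

Let $\gamma\in\HH_r$ take values in $\cB_4$. Its \emph{error} is
\[
\eta(\gamma)\coloneqq\|F\circ\gamma\|+|G(\gamma(0))|.
\]
The error vanishes exactly when $\gamma$ takes values in $X$ and is centered on $\Sigma$. If $r\ge r_j$, we define
\[
\mu_j(\gamma)\coloneqq
\begin{cases}
\min_{T_j}|h\circ\gamma| & \text{if $h\circ\gamma$ has at most $e$ zeros in $\DD_{r_j}$, counted with multiplicity,}\\
0 & \text{otherwise.}
\end{cases}
\]
The number of zeros is locally constant where the minimum is positive, so $\mu_j$ is continuous. For $\gamma\in\HH_2$ we put $\mu(\gamma)\coloneqq\max_j\mu_j(\gamma)$.

The letters $C\ge1$ and $\theta\in(0,1]$ denote constants that depend only on the chart and on $e$, and that may change from line to line. We will repeatedly use the following observation. If $0<\mu\le1$ and $\eta\le\mu^C/C$, then any given expression $C'\mu^{-C'}\eta^{\theta'}$ is as small as we wish, provided that $C$ is large enough.

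\subsection{A retraction onto the space of arcs}

We begin by correcting an approximate arc with the help of a single annulus.

\begin{lemma}\label{lem:one-annulus}
Let $0\le j\le e$. There are constants $C,\theta$ and a continuous map $R_j$ from
\[
\{\gamma\in\HH_{r_j}\mid \|\gamma\|\le3,\ \mu_j(\gamma)>0,\ \eta(\gamma)\le\mu_j(\gamma)^C/C\}
\]
to $\HH_{r_j}$ such that $\eta(R_j\gamma)=0$ and $\|R_j\gamma-\gamma\|\le C\mu_j(\gamma)^{-2}\eta(\gamma)^\theta$. In particular, $R_j\gamma=\gamma$ if $\eta(\gamma)=0$.
\end{lemma}

\begin{proof}
Write $r=r_j$, $\mu=\mu_j(\gamma)$ and $\eta=\eta(\gamma)$. Since $\delta$ and $g$ are bounded on $\cB_4$, both $|\delta\circ\gamma|$ and $|g\circ\gamma|$ are at least $\mu/C$ on $T_j$. The function $\delta\circ\gamma$ has $k\le e$ zeros in $\DD_r$, and they all lie in $\DD_{r-w}$. As $k$ is locally constant in $\gamma$, we may treat each of its values separately.

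Let $q$ be the monic polynomial of degree $k$ with these zeros. It depends continuously on $\gamma$. Put $Q=tq^2$ and divide:
\[
\gamma=p+Q\zeta,\qquad p(t)=\frac1{2\pi i}\int_{|s|=r}\frac{\gamma(s)}{Q(s)}\,\frac{Q(s)-Q(t)}{s-t}\,ds.
\]
Here $\deg p\le2k$ and $\zeta\in\HH_r$. We have $|Q|\ge w^{2k}$ on the circle $|t|=r$. Therefore $p$ and $\zeta$ are continuous in $\gamma$ and bounded by $C$. For the same reason, the remainder modulo $Q$ of any function is bounded by $C$ times its norm.

\emph{Step 1: the finite-dimensional model.}
Let $\mathcal P$ be the set of all pairs $(q,p)$ such that $q$ is monic of degree $k$, $p\in\CC[t]^N$ has degree at most $2k$, and $p$ sends the roots of $tq$ into $\Omega$. This is an open subset of an affine space. If $\varphi$ is holomorphic on $\Omega$, then $\varphi\circ p$ is defined near these roots, so it has a remainder modulo $tq^2$. The remainder is given by the integral above, taken over small circles around the roots, and so it is holomorphic in $(q,p)$. We obtain a holomorphic map on $\mathcal P$,
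\[
\Phi(q,p)\coloneqq\big(f\circ p \bmod tq^2,\ \ \delta\circ p\bmod q,\ \ G(p(0))\big).
\]
For the pair attached to $\gamma$ we have $\varphi\circ p\equiv\varphi\circ\gamma$ modulo $Q$, and hence $|\Phi(q,p)|\le C\eta$.

For such a pair the roots of $q$ lie in $\cD_{r-w}$, the polynomial $p$ is bounded, and $p$ sends the roots of $tq$ into $\cB_3$. So all these pairs lie in a fixed compact subset of $\mathcal P$, which we enlarge to a finite union $L\subset\mathcal P$ of closed cubes. Put $Y=L\cap\Phi^{-1}(0)$.

The compact subanalytic pair $(L,Y)$ can be triangulated by a subanalytic homeomorphism \cite{Hir75}. A regular neighborhood in this triangulation gives a compact subanalytic neighborhood $L'$ of $Y$ in $L$ and a continuous subanalytic retraction $\psi:L'\to Y$. The function $|\psi(y)-y|$ vanishes wherever $\Phi$ does. By the \L ojasiewicz inequality for continuous subanalytic functions on a compact set \cite[Thm.~6.4]{BM88},
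\[
|\psi(y)-y|\le C|\Phi(y)|^\theta\qquad\text{for all }y\in L'.
\]
By compactness, $(q,p)\in L'$ as soon as $\eta$ is small. We set
\[
(q',p')\coloneqq\psi(q,p),\qquad\gamma'\coloneqq p'+t\,q'^2\zeta.
\]
Then $\gamma'$ is continuous in $\gamma$, and $\|\gamma'-\gamma\|\le C\eta^\theta$.

\emph{Step 2: divisibility.}
Put $u=\delta\circ\gamma'$. If the constant in the bound on $\eta$ is large, then $\|\gamma'\|\le7/2$, the roots of $q'$ lie in $\DD_r$, and $|u-\delta\circ\gamma|\le\frac12|\delta\circ\gamma|$ on $|t|=r$. By Rouch\'e's theorem, $u$ has exactly $k$ zeros in $\DD_r$.

Since $\Phi(q',p')=0$, the function $u$ is divisible by $q'$, and $f\circ\gamma'$ is divisible by $tq'^2$. Counting zeros, we see that $u/q'$ does not vanish on $\cD_r$. Consequently
\[
v\coloneqq(f\circ\gamma')/u^2
\]
is holomorphic on $\DD_r$ and continuous on $\cD_r$, and $v(0)=0$. The maximum principle gives $\|v\|\le C\mu^{-2}\eta^\theta$.

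\emph{Step 3: the remaining equations.}
Let $J$ be the $c\times c$ matrix $(\partial f_i/\partial x_l)\circ\gamma'$, and let $J^\sharp$ be its adjugate, so that $JJ^\sharp=u\cdot\mathrm{id}$. We regard $\CC^c$ as the span of the first $c$ coordinate vectors of $\CC^N$. Let $z:\cD_r\to\CC^c$ be continuous, holomorphic on $\DD_r$, and small. Taylor's formula gives
\[
f(\gamma'+uJ^\sharp z)=u^2\big(v+z+E(z)\big),\qquad
E(z)\coloneqq\int_0^1(1-s)\,D^2f(\gamma'+suJ^\sharp z)(J^\sharp z,J^\sharp z)\,ds.
\]
We have $E(0)=0$, and $E$ is $\frac12$-Lipschitz on a ball $\|z\|\le\varepsilon$ whose radius does not depend on $\gamma$. Moreover, $E$ preserves the condition of vanishing at $t=0$.

We may assume that $\|v\|\le\varepsilon/2$. Then $z\mapsto-v-E(z)$ is a contraction of the ball. Its fixed point $z$ depends continuously on $\gamma$ and satisfies $z(0)=0$ and $\|z\|\le2\|v\|$. Define
\[
R_j\gamma\coloneqq\gamma'+uJ^\sharp z.
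\]
The required estimate holds and $f\circ R_j\gamma=0$. By the estimate, $g\circ R_j\gamma$ does not vanish on $|t|=r$. Hence $R_j\gamma$ takes values in $X$ outside a finite set, and therefore everywhere. Finally, its center is $p'(0)\in\Sigma$.
\end{proof}

When an arc is rescaled, the zeros of $h\circ\gamma$ move across the annuli, so no single $R_j$ is enough. We combine them by applying them in order of decreasing radius.

\begin{proposition}\label{prop:retraction}
There are constants $C,\theta$ and a continuous map $R$ from
\[
\mathcal D\coloneqq\{\gamma\in\HH_2\mid\|\gamma\|\le2,\ \mu(\gamma)>0,\ \eta(\gamma)\le\mu(\gamma)^C/C\}
\]
to the space of holomorphic arcs on $X$ centered on $\Sigma$, such that
\begin{equation}\label{eq:estimate}
\sup\nolimits_{\cD_1}|R\gamma-\gamma|\le C\mu(\gamma)^{-C}\eta(\gamma)^\theta.
\end{equation}
\end{proposition}

\begin{proof}
Write $\mu=\mu(\gamma)$ and $\eta=\eta(\gamma)$, and put $\chi_j\coloneqq\max\{0,\,2\mu_j(\gamma)/\mu-1\}$. These are continuous functions of $\gamma$ with values in $[0,1]$, and at least one of them equals $1$. Starting with $\gamma_0=\gamma$, we define $\gamma_j\in\HH_{r_j}$ by
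\[
\gamma_{j+1}\coloneqq\big(\gamma_j+\chi_j\cdot(R_j\gamma_j-\gamma_j)\big)\big|_{\cD_{r_{j+1}}},\qquad 0\le j\le e,
\]
where the second summand is understood to be zero if $\chi_j=0$.

We check by induction that $\gamma_j$ is defined and continuous in $\gamma$, and that it differs from $\gamma$ on $\cD_{r_j}$ by at most $C_j\mu^{-C_j}\eta^{\theta_j}$, for some constants $C_j,\theta_j$. Suppose that this holds for $j$. Since $F$ and $G$ are Lipschitz on $\cB_4$, the error $\eta(\gamma_j)$ has a bound of the same form. If $\chi_j>0$, then $\mu_j(\gamma)>\mu/2$. Taking the constant in the definition of $\mathcal D$ large enough, we get $\|\gamma_j\|\le3$, we get $\mu_j(\gamma_j)\ge\mu/4$ by Rouch\'e's theorem, and $\gamma_j$ lies in the domain of $R_j$. Lemma~\ref{lem:one-annulus} now gives the bound for $j+1$. Continuity at the points where $\chi_j=0$ holds because $R_j\gamma_j-\gamma_j$ is bounded on the set where $\chi_j>0$.

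Let $j$ be an index with $\chi_j=1$. Then $\eta(\gamma_{j+1})=0$, and the later steps only restrict $\gamma_{j+1}$ to smaller discs. So $R\gamma\coloneqq\gamma_{e+1}$ has error zero. It extends to a holomorphic map $\DD_{r_e}\to X$, and $r_e>1$.
\end{proof}

\subsection{Shrinking the disc}

A family $(\gamma_a)_{a\in P}$ of convergent series with values in $\CC^N$ is called \emph{continuous} if, locally on $P$, it is a continuous map to $\HH_r$ for some $r>0$.

\begin{proposition}\label{prop:shrinking}
There is an increasing sequence of integers $M(m)>m$ with the following property. Let $(\gamma_a)_{a\in P}$ be a continuous family of convergent series such that
\[
\gamma_a(0)\in\Sigma\cap\BB_1,\qquad\ord_t(h\circ\gamma_a)\le e,\qquad\ord_t(F\circ\gamma_a)>M(m).
\]
Then for all sufficiently small $\rho>0$, locally uniformly in $a$, we have $\gamma_a^\rho\in\mathcal D$ and
\begin{equation}\label{eq:small}
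\sup\nolimits_{\cD_1}|R(\gamma_a^\rho)-\gamma_a^\rho|\le\rho^{m+1}.
\end{equation}
\end{proposition}

\begin{proof}
We work in a small neighborhood of a point of $P$, and $c_1,c_2,\dots$ are positive constants that may depend on it. Let $H$ be the Taylor polynomial of degree $e$ of $h\circ\gamma_a^\rho$. Its largest coefficient has modulus at least $c_1\rho^e$, and $|h\circ\gamma_a^\rho-H|\le c_2\rho^{e+1}$ on $\cD_2$.

Write $H=b\prod_i(t-\tau_i)$. There are at most $e$ roots and there are $e+1$ annuli, so some $T_j$ is at distance at least $w$ from all the roots. For $t\in T_j$ we have
\[
1+|\tau_i|\le3+|t-\tau_i|\le(1+3/w)\,|t-\tau_i|.
\]
The coefficients of $H$ are bounded by $|b|\prod_i(1+|\tau_i|)$. It follows that $|H|\ge(1+3/w)^{-e}c_1\rho^e$ on $T_j$. By Rouch\'e's theorem, $\mu(\gamma_a^\rho)\ge c_3\rho^e$ for small $\rho$.

On the other hand, $\eta(\gamma_a^\rho)\le c_4\rho^{M(m)+1}$. With $C$ and $\theta$ as in Proposition~\ref{prop:retraction}, it suffices to take $M(m)\coloneqq\lceil(eC+m+1)/\theta\rceil$.
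\end{proof}

Undoing the rescaling, we obtain a formal arc $R_\rho\gamma\coloneqq\big(\iota R(\gamma^\rho)\big)^{1/\rho}$ on $X$ centered on $\Sigma$. If $\rho\le1$ and \eqref{eq:small} holds, the Cauchy estimates show that
\begin{equation}\label{eq:coefficients}
\text{the coefficients of $1,t,\dots,t^m$ in $R_\rho\gamma_a-\gamma_a$ have norm at most $\rho$.}
\end{equation}

\section{The comparison problem}\label{sec:comparison}

\subsection{Preliminaries}

Homotopy equivalences can be recognized locally, in the following sense. Recall that an open cover is numerable if it has a subordinate partition of unity, as every open cover of a metrizable space does.

\begin{theorem}[{\cite{tD71}, \cite[Cor.~4K.2]{Hat02}}]\label{thm:gluing}
Let $\varphi:A\to B$ be a continuous map, and let $(A_\alpha)$ and $(B_\alpha)$ be numerable open covers with $\varphi(A_\alpha)\subset B_\alpha$. For a finite nonempty set $I$ of indices, let $A_I$ and $B_I$ denote the corresponding intersections.
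\begin{enumerate}[label=(\roman*)]
\item If every $A_I\to B_I$ is a homotopy equivalence, then so is $\varphi$. The same holds for weak homotopy equivalences.
\item If every $B_I$ has the homotopy type of a CW complex, then so does $B$.
\end{enumerate}
\end{theorem}

We will apply this to open sets on which the order of $h$ is bounded.

\begin{definition}\label{def:admissible}
An \emph{admissible cylinder} is a set of formal arcs $\UU=\pi_e^{-1}(V)$, where $e\ge1$ and $V\subset\LL_e(X,\Sigma)$ is an open subset such that:
\begin{enumerate}[label=(\roman*)]
\item $V$ is invariant under $\gamma\mapsto\gamma^\rho$ for all $\rho>0$;
\item in some chart, every $\gamma\in V$ satisfies $\gamma(0)\in\BB_1$ and $\ord_t(h\circ\gamma)\le e$.
\end{enumerate}
For $M\ge e$ we denote by $V_M$ the preimage of $V$ in $\LL_M(X)$.
\end{definition}

Since $h$ vanishes on $Z$, an admissible cylinder is an open subset of $\hA$. These sets cover $\hA$ by Lemma~\ref{lem:charts}. The intersection of two of them is admissible: we use the larger of the two integers $e$ and either of the two charts.

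\subsection{From jets to holomorphic arcs}

A jet in $V_M$ need not extend to an arc. The next result says that it does so up to homotopy.

\begin{proposition}\label{prop:local}
Let $\UU=\pi_e^{-1}(V)$ be an admissible cylinder, and let $M=M(e)$ be as in Proposition~\ref{prop:shrinking}. There is a continuous map $\sigma:V_M\to\iota^{-1}(\UU)$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\iota\circ\sigma\circ\pi_M$ is homotopic to the identity of $\UU$;
\item $\sigma\circ\pi_M\circ\iota$ is homotopic to the identity of $\iota^{-1}(\UU)$;
\item $\ev\circ\,\sigma$ and $\ev$ are homotopic as maps $V_M\to\ev(V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $m\ge e$, and let $\gamma$ be a convergent series with $\pi_e(\gamma)\in V$ and $\ord_t(F\circ\gamma)>M(m)$. We say that a radius $\rho_0\in(0,1]$ is \emph{$m$-small} for $\gamma$ if, for every $0<\rho\le\rho_0$, we have $\gamma^\rho\in\mathcal D$, the inequality \eqref{eq:small} holds, and $R_\rho\gamma\in\UU$. In this case $R(\gamma^\rho)\in\iota^{-1}(\UU)$ as well, because $\UU$ is invariant under rescaling.

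Consider a continuous family of such series. By Proposition~\ref{prop:shrinking}, by \eqref{eq:coefficients} and because $V$ is open, each parameter has a neighborhood on which a single radius is $m$-small. If the parameter space is metrizable, a partition of unity then gives $m$-small radii that depend continuously on the parameter.

We apply this first to the jets $\gamma\in V_M$, regarded as polynomials. We obtain continuous $e$-small radii $\rho_1(\gamma)$, and we define
\[
\sigma(\gamma)\coloneqq R(\gamma^{\rho_1(\gamma)}).
\]
By \eqref{eq:small}, the center of $R(\gamma^{s\rho_1(\gamma)})$ is within $s$ of $\gamma(0)$ for $0<s\le1$. Letting $s$ go from $1$ to $0$ proves (iii).

For (i), let $\gamma\in\UU$. Given a real number $s=m+\lambda$, with $m\ge e$ an integer and $0\le\lambda\le1$, consider the polynomial
\[
\gamma_s\coloneqq(1-\lambda)\,\pi_{M(m)}(\gamma)+\lambda\,\pi_{M(m+1)}(\gamma).
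\]
These form a continuous family over $\UU\times[e,\infty)$. Since $\gamma_s\equiv\gamma$ modulo $t^{M(m)+1}$, we have $\ord_t(F\circ\gamma_s)>M(m)$. We apply the local statement above on each strip $\UU\times[m,m+1]$. The strips form a locally finite closed cover, so a partition of unity gives a continuous function $\rho_2(\gamma,s)$ that is $\lfloor s\rfloor$-small for $\gamma_s$. Decreasing it, we may assume that $\rho_2(\gamma,s)\le\min\{1/s,\ \rho_1(\pi_M\gamma)\}$. Put
\[
K_s(\gamma)\coloneqq R_{\rho_2(\gamma,s)}\,\gamma_s\in\UU.
\]
This is continuous in $(\gamma,s)$. By \eqref{eq:coefficients}, the coefficients of order at most $s$ of $K_s(\gamma)-\gamma$ have norm at most $1/s$. Hence $K$ extends continuously to $s=\infty$, with $K_\infty=\mathrm{id}$.

It remains to connect $K_e$ with $\iota\circ\sigma\circ\pi_M$. Rescaling deforms $K_e(\gamma)$ inside $\UU$ to $\iota R((\pi_M\gamma)^\rho)$ with $\rho=\rho_2(\gamma,e)$. Increasing $\rho$ to $\rho_1(\pi_M\gamma)$ then leads to $\iota\sigma(\pi_M\gamma)$. This proves (i).

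For (ii), let $\gamma\in\iota^{-1}(\UU)$. Near $t=0$ it takes values in the chart, locally uniformly in $\gamma$. So the series
\[
\beta_\lambda\coloneqq(1-\lambda)\,\pi_M(\gamma)+\lambda\gamma,\qquad0\le\lambda\le1,
\]
form a continuous family over $\iota^{-1}(\UU)\times[0,1]$, and $\ord_t(F\circ\beta_\lambda)>M$. Since $[0,1]$ is compact, there is a continuous function $\rho_3(\gamma)\le\rho_1(\pi_M\gamma)$ that is $e$-small for all the $\beta_\lambda$.

We now concatenate three homotopies in $\iota^{-1}(\UU)$. The first decreases the radius in $\sigma(\pi_M\gamma)=R(\beta_0^{\rho_1})$ from $\rho_1$ to $\rho_3$. The second is $\lambda\mapsto R(\beta_\lambda^{\rho_3})$. It ends at $R(\gamma^{\rho_3})$, which equals $\gamma^{\rho_3}$ by \eqref{eq:estimate}, because the error of $\gamma^{\rho_3}$ is zero. The third is $\rho\mapsto\gamma^\rho$ for $\rho_3\le\rho\le1$, and it ends at $\gamma$.
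\end{proof}

We can now answer \eqref{eq:CP}.

\begin{theorem}\label{thm:comparison}
The map $\iota:\A\to\hA$ is a homotopy equivalence, and $\hA$ has the homotopy type of a CW complex.
\end{theorem}

\begin{proof}
The admissible cylinders form a numerable cover of $\hA$ that is closed under finite intersections, and their preimages form a numerable cover of $\A$. Each map $\iota^{-1}(\UU)\to\UU$ is a homotopy equivalence by Proposition~\ref{prop:local}(i) and (ii). The first claim follows from Theorem~\ref{thm:gluing}(i).

By Proposition~\ref{prop:local}(i), each $\UU$ is a homotopy retract of the complex space $V_M$, which is triangulable. Hence $\UU$ has the homotopy type of a CW complex \cite[Prop.~A.11]{Hat02}, and Theorem~\ref{thm:gluing}(ii) applies.
\end{proof}

\section{The homotopy type of the arc space}\label{sec:type}

\subsection{Preliminaries}

We need two known results. The first is a form of the local Lefschetz theorem.

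\begin{theorem}[Hamm, Hamm--L\^e, \cite{Ham71, HL90}]\label{thm:depth}
Let $W$ be a complex space that is locally defined by at most $k$ equations in a manifold of dimension $D$. Let $B\subset W$ be a closed analytic subset of dimension at most $b$. Then the pair $(W,W\setminus B)$ is $(D-k-b-1)$-connected.
\end{theorem}

Let us recall how this follows from the statement for links. Choose a Whitney stratification of $W$ in which $B$ is a union of strata. A normal slice to a stratum of dimension $i$ is defined by $k$ equations in $\CC^{D-i}$, so its link is $(D-k-i-2)$-connected. A neighborhood of the stratum is a bundle of cones over this link. One concludes by removing the strata of $B$ in order of increasing dimension.

The second result bounds the dimension of the set of jets that have high order along a subscheme.

\begin{proposition}[{\cite{EM04, ELM04}}]\label{prop:dimension}
Let $X\subset\CC^N$ be an affine variety of dimension $n$ which is a local complete intersection with rational singularities. Let $\mathfrak b\subset\CC[x_1,\dots,x_N]$ be an ideal that does not vanish identically on $X$. There is $\varepsilon>0$ such that, for all $M\ge e\ge0$,
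\[
\dim\{\gamma\in\LL_M(X)\mid\ord_\gamma\mathfrak b>e\}\le(M+1)n-\varepsilon(e+1).
\]
\end{proposition}

\begin{proof}
Gorenstein rational singularities are canonical, so the pair $(X,\mathfrak b^\varepsilon)$ is log canonical for some $\varepsilon>0$. By inversion of adjunction for local complete intersections \cite{EM04}, the pair $(\CC^N,\mathcal I_X^{N-n}\mathfrak b^\varepsilon)$ is log canonical near $X$.

By the formula for the codimension of contact loci \cite{ELM04}, the arcs $\gamma$ on $\CC^N$ with $\ord_\gamma\mathcal I_X\ge M+1$ and $\ord_\gamma\mathfrak b\ge e+1$ then have codimension at least $(N-n)(M+1)+\varepsilon(e+1)$. This is the codimension of our set of jets in $\LL_M(\CC^N)=\CC^{(M+1)N}$.
\end{proof}

\subsection{Rational complete intersections}

The gain $\varepsilon(e+1)$ in Proposition~\ref{prop:dimension} does not depend on $M$. This is what allows us to use Proposition~\ref{prop:local}, in which we have no control on the size of $M(e)$.

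\begin{theorem}\label{thm:rational}
Let $X$ be an algebraic variety which is a local complete intersection with rational singularities, and let $Z\ne X$ and $\Sigma$ be algebraic. Then $\ev:\hA\to\Sigma$ is a homotopy equivalence.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:comparison} and Whitehead's theorem, it is enough to show that $\ev$ is a weak homotopy equivalence.

Consider all the algebraic charts $\alpha$ whose function $h_\alpha$ does not vanish identically on the affine open set $X_\alpha$. Put
\[
\Sigma_\alpha\coloneqq\Sigma\cap X_\alpha\cap\BB_1,\qquad\WW_\alpha\coloneqq\{\gamma\in\hA\mid\gamma(0)\in\Sigma_\alpha,\ h_\alpha\circ\gamma\ne0\}.
\]
By Lemma~\ref{lem:charts}, the $\WW_\alpha$ cover $\hA$. The $\Sigma_\alpha$ cover $\Sigma$, because every point of $X$ is the center of an arc not contained in $Z$. By Theorem~\ref{thm:gluing}(i), we only need to treat a finite intersection $\WW_I\to\Sigma_I$.

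Fix $\alpha\in I$ and work in this chart. An arc is contained in a finite union of subvarieties if and only if it is contained in one of them. Hence $\WW_I$ consists of the arcs centered on $\Sigma_I$ that are not contained in a certain closed algebraic subset $Z'\subsetneq X_\alpha$, which contains the zeros of $h_\alpha$ on $X_\alpha$. Put $\mathfrak b=h_\alpha\mathcal I_{Z'}$. Then $\WW_I$ is the increasing union of the admissible cylinders
\[
\UU_e\coloneqq\{\gamma\in\WW_I\mid\ord_\gamma\mathfrak b\le e\},\qquad e\ge1,
\]
each defined by the set $V$ of all $e$-jets centered on $\Sigma_I$ with $\ord_\gamma\mathfrak b\le e$.

Fix $e$, let $M$ be as in Proposition~\ref{prop:local}, and let $W$ be the space of $M$-jets centered on $\Sigma_I$. Rescaling shows that $\ev:W\to\Sigma_I$ is a homotopy equivalence. Let $n=\dim X$, and let $s$ be the number of components of $G$. Then $W$ is locally defined by $(N-n)(M+1)+s$ equations in $\CC^{(M+1)N}$, and the dimension of $W\setminus V_M$ is bounded by Proposition~\ref{prop:dimension}. By Theorem~\ref{thm:depth}, the pair $(W,V_M)$ is $k(e)$-connected, where
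\[
k(e)\coloneqq\lceil\varepsilon(e+1)\rceil-s-1.
\]
So $\ev:V_M\to\Sigma_I$ induces bijections on the homotopy sets and groups in degrees less than $k(e)$.

The same then holds for $\ev:\UU_e\to\Sigma_I$. Injectivity follows from the factorization through $\pi_M:\UU_e\to V_M$, which has a left homotopy inverse by Proposition~\ref{prop:local}(i). Surjectivity follows from Proposition~\ref{prop:local}(iii). Here all base points are accounted for, since every path component of $\UU_e$ meets the image of $\iota\circ\sigma$.

Finally, every compact subset of $\WW_I$ lies in some $\UU_e$, and $k(e)\to\infty$. Hence $\WW_I\to\Sigma_I$ is a weak homotopy equivalence.
\end{proof}

\subsection{Cones}

Let $S\subset\PP^{N-1}$ be a projective manifold and let $X\subset\CC^N$ be the cone over it. We take $Z=\{0\}$, and $\Sigma=X$ or $\Sigma=\{0\}$. For $\gamma\in\A$, the map $t\mapsto[\gamma(t)]$ extends over the zeros of $\gamma$ to a holomorphic map $[\gamma]:\DD_1\to S$. Its value $\ell(\gamma)\coloneqq[\gamma](0)$ is the direction of the leading coefficient of $\gamma$. In general this direction jumps when the order of $\gamma$ does. The following standard bubbling argument shows that a jump requires a rational curve.

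\begin{lemma}\label{lem:bubbles}
If $S$ contains no rational curve, then the map $\A\times\DD_1\to S$, $(\gamma,t)\mapsto[\gamma](t)$, is continuous.
\end{lemma}

\begin{proof}
Let $\gamma_k\to\gamma$ in $\A$, and let $r<1$ be such that $\gamma$ has no zero on $|t|=r$. The current $dd^c\log|\gamma_k|^2$ is the sum of the pullback of the Fubini--Study form by $[\gamma_k]$ and of positive masses at the zeros of $\gamma_k$. So the area of $[\gamma_k]$ on $\DD_r$ is at most $\int_{|t|=r}d^c\log|\gamma_k|^2$, which is bounded for large $k$.

Suppose that the derivatives of the $[\gamma_k]$ are unbounded on a compact subset of $\DD_r$. Then Brody's reparametrization lemma \cite{Bro78} gives a nonconstant holomorphic map $\CC\to S$ of finite area. Such a map is rational, a contradiction. Hence the $[\gamma_k]$ are locally equicontinuous on $\DD_r$. They converge to $[\gamma]$ away from the zeros of $\gamma$, and therefore locally uniformly on $\DD_r$.
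\end{proof}

\begin{theorem}\label{thm:cones}
If $S$ contains no rational curve, then $\ell:\A\to S$ is a homotopy equivalence.
\end{theorem}

\begin{proof}
The map $\ell$ is continuous by Lemma~\ref{lem:bubbles}. By Theorems~\ref{thm:gluing} and~\ref{thm:comparison}, it suffices to show that $\ell^{-1}(U)\to U$ is a weak homotopy equivalence for every open $U\subset S$ on which some coordinate, say $x_1$, does not vanish. We identify $S\cap\{x_1\ne0\}$ with $X\cap\{x_1=1\}$. Then $\ell$ has a section $\kappa$ over $U$, which sends $y$ to the arc $t\mapsto ty$.

Let $\varphi:P\to\ell^{-1}(U)$ be continuous, with $P$ compact. We claim that $\varphi$ is homotopic to $\kappa\circ\ell\circ\varphi$. By Lemma~\ref{lem:bubbles}, after rescaling by a small constant we may write each arc of the family as $a(t)\,y(t)$. Here $a$ is a nonzero function, $y$ is an arc on $X\cap\{x_1=1\}$, and both depend continuously on the parameter. For $0\le s\le1$, we apply in turn the homotopies
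\[
a(t)\,y((1-s)t),\qquad\big(1-s+st^2\big)a(t)\,y(0),\qquad\big((1-s)t^2a(t)+st\big)\,y(0).
\]
All these arcs are nonzero, are centered on $\Sigma$, and have leading direction $y(0)$. This proves the claim.

In particular, every path component of $\ell^{-1}(U)$ meets the image of $\kappa$, and a sphere in $\ell^{-1}(U)$ is nullhomotopic whenever its image in $U$ is. As $\ell\circ\kappa=\mathrm{id}$, the map $\ell$ is bijective on path components and on all homotopy groups.
\end{proof}

\begin{example}\label{ex:examples}
\begin{enumerate}[label=(\roman*), wide]
\item Let $X=\{x^2+y^3=z^5\}$. The space of formal arcs through the origin has eight irreducible components, and a generic part of each of them is open for coefficientwise convergence \cite{FLZ26}. By Theorem~\ref{thm:rational}, this space remains contractible after the constant arc is removed. The same holds for every Du Val singularity.

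\item Let $X\subset\CC^3$ be the cone over a smooth plane curve of degree $d$, and let $Z=\Sigma=\{0\}$. If $d\le2$, then $\A$ and $\hA$ are contractible. If $d\ge3$, they have the homotopy type of a closed surface of genus $(d-1)(d-2)/2$. For $d=3$ the cone is log canonical, so Theorem~\ref{thm:rational} does not extend to log canonical hypersurfaces.
\end{enumerate}
\end{example}

\end{document}
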